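\documentclass[12pt,twoside]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}
\usepackage[margin=1.25in]{geometry}

\title[The limits of Mukai's classification]{The limits of Mukai's classification in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\MO}{\mathcal{O}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ev}{ev}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{step}{Step}
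\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{nota}[thm]{Notation}
\numberwithin{equation}{thm}

\begin{document}

\begin{abstract}
In characteristic two we construct, for every $n\geq 4$, a smooth Fano $n$-fold with $\Pic X=\Z H$ and $-K_X\sim (n-3)H$ which violates Kodaira vanishing, has no free rational curve, and does not lift to characteristic zero. In characteristic $p$ there are such examples of Picard number one and coindex $3p-2$ in every dimension $n \geq 3p-2$, and the linear growth in $p$ is optimal for the failure of the vanishing of $H^1$. We also show that Mukai's description fails for factorial terminal prime Fano threefolds. Under a mild assumption on $|-K_X|$, prime Fano threefolds that are not Cohen--Macaulay exist exactly in characteristic two and genus six.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

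Over the complex numbers, a Fano manifold is well understood when its index is close to its dimension $n$. Index $n+1$ and index $n$ characterise projective spaces and quadrics, index $n-1$ gives the del Pezzo manifolds, and the manifolds of index $n-2$ were classified by Mukai \cite{Muk89}; see also \cite{Mel99}. Bayer--Kuznetsov--Macr\`i gave a complete proof in the prime case, and their theorem allows factorial terminal singularities \cite[Theorem 1.1]{BKM25}. These classifications start from Kodaira vanishing, which supplies enough sections to cut the variety down to a surface. For index $n-3$, the fundamental divisor still has at least $n-2$ independent sections \cite{Liu19}.

In positive characteristic, Tanaka constructed Mukai bundles on smooth prime Fano threefolds \cite{Tan26}, and Kanemitsu--Tanaka deduced that Mukai's description of these threefolds holds without change \cite{KT26}. One then wants to know how far the agreement with characteristic zero goes. We show that it breaks down in two directions: for smooth varieties of index $n-3$, and for threefolds with factorial terminal singularities.

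\begin{dfn}
A {\em Fano manifold} is a smooth projective variety $X$ with $-K_X$ ample. Assume $\rho(X)=1$, and let $H$ be an ample divisor which generates $\Pic X$ modulo numerical equivalence. The integer $r$ with $-K_X\equiv rH$ is the {\em index} of $X$, and $\dim X+1-r$ is its {\em coindex}.
\end{dfn}

Mukai's theorem thus concerns coindex three. Our first result says that, in any positive characteristic, one fixed coindex admits pathological examples in all dimensions where it can occur.

\begin{thm}[Theorem \ref{t smooth}]\label{intro smooth}
Let $k$ be an algebraically closed field of characteristic $p>0$ and take an integer $n\geq 3p-2$. Then there exists an $n$-dimensional Fano manifold $X$ over $k$ with the following properties.
\begin{enumerate}
\item $\rho(X)=1$, the coindex of $X$ is $3p-2$, and $H^n=2$.
\item $H^1(X,\MO_X(-H))\neq 0$ and $\chi(X,\MO_X)=0$.
\item $X$ contains no free rational curve.
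\item $X$ lifts neither to $W_2(k)$ nor to characteristic zero.
\item If $p=2$, then $\Pic X=\Z H$, $-K_X\sim (n-3)H$, and $h^0(X,\MO_X(H))=1$.
\end{enumerate}
\end{thm}

An argument of Ekedahl and Koll\'ar bounds the coindex from below (Proposition \ref{p lower}). Combining the two, we find the order of magnitude of the threshold.

\begin{cor}
Let $c(p)$ be the least coindex of a Fano manifold $X$ over $k$ with $\dim X\geq 2$ and $\rho(X)=1$ such that $H^1(X,L^{-1})\neq 0$ for some ample line bundle $L$. Then $p-1\leq c(p)\leq 3p-2$.
\end{cor}

The Fano counterexamples to Kodaira vanishing in \cite{LR97}, \cite{Kov18}, \cite{Tot19} have Picard number at least two. The closest earlier result is due to Waldron--Witaszek \cite{WW26}, who found an irregular Fano fourfold without free rational curves in characteristic two. Their fourfold is the quotient of a $(2,3)$ complete intersection by the derivation $\sum x_i^2\partial/\partial x_i$, and a vector field of this kind had already been used by Maddock \cite{Mad16}. We take the idea of such a quotient from these papers.

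We now turn to singular threefolds.

\begin{dfn}\label{d singular}
A {\em factorial prime Fano threefold} is a normal projective threefold $X$ with isolated singularities such that $-K_X$ is an ample Cartier divisor and $\Cl X=\Z K_X$. Its {\em genus} $g$ is given by $(-K_X)^3=2g-2$. We call $|-K_X|$ {\em almost very ample} if it is base point free and the induced morphism $X\to\P^N$ is a closed immersion over the complement of a finite subset of $\P^N$.
\end{dfn}

\begin{thm}[Theorem \ref{t genus}, Theorem \ref{t example}]\label{intro singular}
Let $k$ be an algebraically closed field of characteristic $p>0$.
\begin{enumerate}
\item Let $X$ be a factorial prime Fano threefold over $k$ such that $|-K_X|$ is almost very ample. If $X$ is not Cohen--Macaulay, then $p=2$, $g=6$, $h^0(X,-K_X)=7$, and a general member of $|-K_X|$ is an Enriques surface.
\item If $p=2$, then there exists such a non-Cohen--Macaulay threefold with terminal singularities.
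\end{enumerate}
\end{thm}

Every variety in \cite[Theorem 1.1]{BKM25} is Cohen--Macaulay. Hence the analogue of that theorem in positive characteristic, which is left open in \cite{BKM25}, is false if the hypotheses are kept as they stand.

\begin{rem}
We do not decide whether every {\em smooth} Fano variety of coindex at most three and dimension at least four appears in the characteristic zero lists. Theorem \ref{intro smooth} misses this range by one.
\end{rem}

\subsection{Proof of Theorem \ref{intro smooth}}

Let $D$ be a derivation of degree one of $k[x_0,\dots,x_{n+1}]$ with $D^p=0$ and with only finitely many zeros on $\P^{n+1}$. Away from these zeros, the quotient $Z$ of $\P^{n+1}$ by $D$ is smooth, the line bundle $\MO(1)$ descends to $Z$, and passing to $Z$ lowers the index by $p-1$. We take $X$ to be a hypersurface in $Z$. The main point is that invariant forms of degree $2p$ already generate first order jets on $Z$, whatever $n$ is (Proposition \ref{p jets}). Thus a single equation of degree $2p$ cuts out a smooth projective variety, and its coindex is $(p-1)+(2p-1)$.

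\subsection{Proof of Theorem \ref{intro singular}}

If $X$ is not Cohen--Macaulay, then a general member of $|-K_X|$ is an Enriques surface with trivial canonical bundle. As in \cite{Tan26}, we pass to the generic member $T$. By looking at cycles on $T\times T$, we see that the Galois group acts irreducibly on the orthogonal complement of $H:=-K_X|_T$ in the Enriques lattice. This forces the complement to be the root lattice $A_9$ or $D_9$, so that $H$ is a multiple of a class of square $10$ or $4$. A refinement of Tanaka's weak Brill--Noether inequality shows that $H$ is primitive, and we get $H^2=10$.

The example is the quotient of a complete intersection in $\P^3\times\P^3$ by the exchange of the factors. In characteristic zero, this is a classical Fano--Enriques threefold with eight non-Gorenstein points \cite{Bay94}, \cite{San95}. In characteristic two these points merge and the torsion of the class group disappears. The resulting singularity has the same shape as Totaro's terminal singularity $\mathbb G_m^3/(\Z/2)$ \cite{Tot19}.

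\section{Preliminaries}

\subsection{Notation}

\begin{enumerate}
\item The base field $k$ is algebraically closed of characteristic $p>0$. The letter $\ell$ denotes a prime different from $p$.
\item A {\em variety} is an integral separated scheme of finite type over a field. Linear and numerical equivalence are written $\sim$ and $\equiv$.
\item A {\em free rational curve} on a smooth variety $X$ is a nonconstant morphism $\gamma:\P^1\to X$ such that $\gamma^*T_X$ is globally generated.
\item A smooth projective variety {\em lifts to characteristic zero} if it is the closed fibre of a smooth proper scheme over a discrete valuation ring of mixed characteristic.
\item The discrepancy of a prime divisor $E$ over $X$ is denoted by $a(E,X)$. We say that $X$ is {\em terminal} if $a(E,X)>0$ for every exceptional prime divisor $E$ on a normal birational model of $X$.
\end{enumerate}

\subsection{A lower bound for the coindex}

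We use bend-and-break with its optimal constant \cite[Theorem 1.1]{JLR25}. Let $Y$ be a projective variety, $H$ a nef Cartier divisor, and $C$ a curve in the smooth locus of $Y$ with $K_Y\cdot C<0$. Then $Y$ contains a rational curve $R$ with
\[
H\cdot R\leq (\dim Y+1)\frac{H\cdot C}{-K_Y\cdot C}.
\]
The following is the argument of \cite{Eke88} and \cite[Section II.6]{Kol96}, with this constant inserted.

\begin{prop}\label{p lower}
Let $X$ be a Fano manifold of dimension $n\geq2$ and index $r$ with $\rho(X)=1$. If $H^1(X,L^{-1})\neq0$ for an ample line bundle $L$, then $n+1-r\geq p-1$.
\end{prop}

\begin{proof}
We have $H^1(X,L^{-p^e})=0$ for $e\gg0$. After replacing $L$ by a power, we may therefore assume that Frobenius kills a nonzero class in $H^1(X,L^{-1})$. Represent this class by a cocycle $(a_{ij})$ and write $a_{ij}^p=f_i-f_j$. In the affine bundle with transition rules $z_i-z_j=a_{ij}$, the equations $z_i^p=f_i$ define a finite cover $Y'\to X$ of degree $p$. If one of the $f_i$ were a $p$-th power at the generic point, then by normality each $f_i$ would be the $p$-th power of a regular section, and the class would vanish. Thus $Y'$ is integral. By adjunction, $\omega_{Y'}$ is the pullback of $\omega_X\otimes L^{1-p}$.

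Let $Y$ be the normalisation of $Y'$ and let $C\subset Y$ be a general complete intersection curve. The conductor is effective and $L\equiv mH$ for some integer $m\geq1$, so $-K_Y\cdot C\geq (r+p-1)H\cdot C$. Bend-and-break gives $1\leq H\cdot R\leq (n+1)/(r+p-1)$.
\end{proof}

\subsection{Enriques surfaces}\label{ss Enriques}

The following facts can be found in \cite{BM76}, \cite{CD89}, \cite{CDL}. Let $S$ be a smooth projective surface with $K_S\sim0$ and $b_1(S)=0$.

\begin{enumerate}
\item[(E1)] Either $S$ is a K3 surface, or $p=2$ and $S$ is a non-classical Enriques surface. In both cases, $H^1(S,L)=H^1(S,L^{-1})=0$ for every ample line bundle $L$.
\item[(E2)] In the Enriques case, $\chi(\MO_S)=1$ and $h^1(\MO_S)=1$. The group $\Pic S$ is the even unimodular lattice $E_{10}$ of signature $(1,9)$, and $\Pic S\otimes\Q_\ell=H^2(S,\Q_\ell(1))$.
\item[(E3)] The lattice $E_{10}$ has a basis of $(-2)$-vectors $\alpha_0,\dots,\alpha_9$, whose diagram is the chain $\alpha_1,\dots,\alpha_9$ with $\alpha_0$ attached to $\alpha_3$. Its isometry group is $W\times\{\pm1\}$, where $W$ is generated by the reflections in the $\alpha_i$. Every vector of positive square is carried by an isometry to a vector $h$ with $h\cdot\alpha_i\geq0$ for all $i$. The stabiliser of such an $h$ is generated by the reflections in those $\alpha_i$ which are orthogonal to $h$.
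\end{enumerate}

\section{Fano manifolds of bounded coindex}

\subsection{A quotient of projective space}

\begin{nota}\label{n D}
Fix $n\geq3p-2$, and set $N:=n+1$ and $R:=k[x_0,\dots,x_N]=\bigoplus_m R_m$. Define a derivation $D$ of $R$ by
\[
D:=\sum_{i=1}^N x_{i-1}^2\frac{\partial}{\partial x_i}\quad\text{if }p=2,\qquad
D:=\sum_{i=0}^N x_i^2\frac{\partial}{\partial x_i}\quad\text{if }p>2.
\]
It raises degrees by one, and hence induces maps $D:\MO_{\P^N}(m)\to\MO_{\P^N}(m+1)$. The derivation $D^p$ kills every $x_i$; for $p>2$ this follows from $D^jx_i=j!\,x_i^{j+1}$. Thus $D^p=0$.

Let $\Sigma\subset\P^N$ be the set of points at which $(Dx_0,\dots,Dx_N)$ is a multiple of $(x_0,\dots,x_N)$. If $p=2$, then $\Sigma=\{[0:\dots:0:1]\}$. If $p>2$, then $\Sigma$ consists of the points with coordinates in $\{0,1\}$. In particular, $\Sigma$ is finite. Set $U:=\P^N\setminus\Sigma$.

Let $Z$ be the topological space $U$ equipped with the sheaf of rings $\MO_Z:=\Ker(D|_{\MO_U})$, and let $\pi:U\to Z$ be the natural morphism. Set $\MO_Z(m):=\Ker(D|_{\MO_U(m)})$.
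\end{nota}

\begin{lem}\label{l local}
Every closed point $P\in U$ has an affine open neighbourhood on which there are a section $z$ of $\MO_U(-1)$ and a generator $h$ of $\MO_U(1)$ with $Dz=1$ and $Dh=0$. On this neighbourhood, $\MO_Z(m)=\MO_Zh^m$ and
\begin{equation}\label{e Taylor}
\pi_*\MO_U(m)=\bigoplus_{j=0}^{p-1}\MO_Z(m+j)\,z^j.
\end{equation}
\end{lem}

\begin{proof}
Since $P\notin\Sigma$, there are linear forms $l$ and $l'$ with $l(P)\neq0$, $l'(P)=0$, and $(Dl')(P)\neq0$. Set $u:=l'/l$ and $w:=D^{p-1}(u^{p-1})$. Then $w$ has degree $p-1$, $Dw=0$, and
\[
w\equiv(p-1)!\,(Du)^{p-1}\pmod u.
\]
Hence $w(P)\neq0$, and we may take $z:=D^{p-2}(u^{p-1})/w$ and $h:=l^p/w$.

If $D^{j+1}a=0$ with $0\leq j<p$, then $D^j$ kills $a-z^j(D^ja)/j!$. By induction on $j$, the left-hand side of (\ref{e Taylor}) is the sum of the terms on the right. Applying powers of $D$, we see that the sum is direct.
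\end{proof}

\begin{prop}\label{p Z}
The following hold.
\begin{enumerate}
\item $Z$ is a smooth variety, and $\pi$ is finite, flat, and purely inseparable of degree $p$.
\item $\MO_Z(1)$ is a line bundle, $\MO_Z(m)=\MO_Z(1)^{\otimes m}$, and $\pi^*\MO_Z(1)\simeq\MO_U(1)$.
\item There is a homomorphism $\beta:\MO_Z(p)\to\Omega^1_Z$ which fits into an exact sequence of vector bundles
\[
0\to\MO_U(p)\xrightarrow{\pi^*\beta}\pi^*\Omega_Z^1\to\Omega^1_U\xrightarrow{da\mapsto Da}\MO_U(1)\to0.
\]
In particular, $\pi^*\omega_Z\simeq\MO_U(-N-2+p)$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $\Spec A$ be a neighbourhood as in Lemma \ref{l local} and set $B:=\Ker(D|_A)$. Then $A^p\subset B\subset A$, so $B$ is a finitely generated $k$-algebra. For $v:=hz$ and $b:=v^p\in B$, the decomposition (\ref{e Taylor}) gives
\[
A=B[v]/(v^p-b),\qquad Dv=h.
\]
As $A$ is regular and faithfully flat over $B$, the ring $B$ is regular. The scheme $Z$ is separated because it is finite over the Frobenius twist of $U$. Thus (1) holds, and (2) follows from Lemma \ref{l local}.

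Let us show (3). Given a local section $s$ of $\MO_Z(1)$, choose $a\in\MO_U$ with $Da=s$. Since $a$ is unique modulo $\MO_Z$, the form $d(a^p)\in\Omega^1_Z$ depends only on $s$. The resulting map is $p$-linear, so it defines $\beta$. Locally we have $\beta(h^p)=db$. The presentation of $A$ yields
\[
\Omega^1_A=\bigl((\Omega^1_B\otimes_BA)/A\,db\bigr)\oplus A\,dv.
\]
As $\Omega^1_A$ and $\Omega^1_B$ are both locally free of rank $N$, the form $db$ vanishes nowhere and the sequence is exact. The last assertion follows by taking determinants.
\end{proof}

\subsection{Invariant forms of degree $2p$}

Set
\[
V:=\{f\in R_{2p}\mid Df=0\}\subset H^0(Z,\MO_Z(2p)).
\]
This space contains $D^{p-1}(R_{p+1})$ and the $p$-th powers of all quadratic forms.

\begin{prop}\label{p jets}
Let $P\in Z$ be a closed point with maximal ideal $\m\subset\MO_{Z,P}$. Then the restriction map $V\to\MO_Z(2p)\otimes\MO_{Z,P}/\m^2$ is surjective.
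\end{prop}

\begin{proof}
Let $\n\subset\MO_{U,P}$ be the maximal ideal. We use $l,l',u,z$ from the proof of Lemma \ref{l local}, and $v,b$ from the proof of Proposition \ref{p Z}.

Take $s\in\MO_Z(2p)_P$. Since $(p-1)!=-1$, we have $s=D^{p-1}t$ for $t:=-z^{p-1}s\in\MO_U(p+1)_P$. Choose $F\in R_{p+1}$ with $F-t\in\n^{p+1}\MO_U(p+1)_P$. Each application of $D$ lowers the order of vanishing by at most one. Hence $f:=D^{p-1}F\in V$ satisfies
\[
(s-f)/l^{2p}\in\m\cap\n^2.
\]

By Proposition \ref{p Z}(3), the kernel $(\m\cap\n^2)/\m^2$ of $\m/\m^2\to\n/\n^2$ is the line spanned by $db$. Write $u=\sum_jc_jv^j$ with $c_j\in\MO_{Z,P}$. Then $u^p=\sum_jc_j^pb^j$, and so
\[
d(u^p)=(Du/h)^p\,db\quad\text{in }\Omega^1_Z.
\]
As $(Du)(P)\neq0$, the class of $u^p$ spans this line. Therefore, for some $c\in k$, the section $s$ agrees modulo $\m^2$ with $f+c\,l^{2p}u^p=f+c\,(ll')^p\in V$.
\end{proof}

\subsection{The examples}

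\begin{thm}\label{t smooth}
We use Notation \ref{n D}. Let $X\subset Z$ be the zero scheme of a general element $f\in V$ and set $H:=\MO_Z(1)|_X$. Then $X$ is an $n$-dimensional Fano manifold which satisfies (1)--(5) of Theorem \ref{intro smooth}.
\end{thm}

\begin{proof}
Let $Y\subset\P^N$ be the hypersurface defined by $f$. Since $V$ contains every $x_i^{2p}$ and $\Sigma$ is finite, we have $Y\subset U$, and $Y=\pi^{-1}(X)$ as schemes. The induced finite flat morphism $Y\to X$ is again denoted by $\pi$. The operator $D$ is $\MO_Z$-linear, so it acts on the sheaves $\MO_Y(m)$, and (\ref{e Taylor}) restricts to local decompositions
\begin{equation}\label{e TaylorY}
\pi_*\MO_Y(m)=\bigoplus_{j=0}^{p-1}\MO_X((m+j)H)\,z^j.
\end{equation}
Note also that $H^0(Y,\MO_Y(m))=R_m$ for all $m<2p$.

\setcounter{step}{0}

\begin{step}
$X$ is a Fano manifold and (1) holds.
\end{step}

By Proposition \ref{p jets}, being singular at a given point of $Z$ imposes $N+1$ independent conditions on $V$. Hence $X$ is smooth of dimension $n$. It is connected and proper because so is $Y$. The line bundle $H$ is ample since $\pi^*H=\MO_Y(1)$, and $pH^n=\deg Y=2p$. By adjunction and Proposition \ref{p Z}(3),
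\[
\pi^*\omega_X\simeq\MO_Y(-N-2+3p)=\MO_Y(-(n+3-3p)).
\]
The Picard group of any hypersurface of dimension at least three, singular or not, is generated by $\MO(1)$ \cite[Expos\'e XII, Corollaire 3.7]{SGA2}. Since the kernel of $\pi^*:\Pic X\to\Pic Y$ consists of numerically trivial classes, $H$ generates $\Pic X$ modulo numerical equivalence and $-K_X\equiv(n+3-3p)H$. This divisor is ample because $n\geq3p-2$.

\begin{step}
(2) and (4) hold.
\end{step}

Let $\mathcal K$ be the kernel of $D^2$ on $\pi_*\MO_Y(-1)$. By (\ref{e TaylorY}), there is an exact sequence
\[
0\to\MO_X(-H)\to\mathcal K\xrightarrow{D}\MO_X\to0.
\]
As $H^0(X,\mathcal K)\subset H^0(Y,\MO_Y(-1))=0$, we get $H^1(X,\MO_X(-H))\neq0$.

The kernels of the powers of $D$ filter $\pi_*\MO_Y(m)$ with graded pieces $\MO_X((m+j)H)$ for $0\leq j<p$. Thus the polynomial $\chi(m):=\chi(X,\MO_X(mH))$ satisfies
\[
\sum_{j=0}^{p-1}\chi(m+j)=\chi(Y,\MO_Y(m))=\sum_{i=0}^{2p-1}\binom{m-i+n}{n}.
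\]
This equation has only one solution in $\Q[m]$, namely
\[
\chi(m)=\binom{m-p+1+n}{n}+\binom{m-2p+1+n}{n}.
\]
Since $n\geq2p-1$, we obtain $\chi(X,\MO_X)=0$. This proves (2).

If $X$ lifted to $W_2(k)$, then $H^i(X,\MO_X(-H))$ would vanish for $i<\min\{n,p\}$ \cite[Corollaire 2.8]{DI87}, in particular for $i=1$. If $X$ lifted to characteristic zero, then the generic fibre would be a Fano manifold, and so $\chi(X,\MO_X)=1$. Both conclusions contradict (2).

\begin{step}
(3) holds.
\end{step}

Let $\beta_X:\MO_X(pH)\to\Omega^1_X$ be the homomorphism induced by $\beta$. We claim that $\beta_X\neq0$. Suppose otherwise. Then on each chart $d(b|_X)=0$, so $b|_X=c^p$ for some $c\in\MO_X$. The local section $z':=z-c/h$ of $\MO_Y(-1)$ satisfies $Dz'=1$ and $z'^p=0$. Two sections with these properties differ by a nilpotent section of $\MO_X(-H)$, and hence coincide. They therefore glue to a nonzero element of $H^0(Y,\MO_Y(-1))$, which is absurd.

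Suppose that $X$ has a free rational curve $\gamma$. Its deformations dominate $X$, so we may assume $\gamma^*\beta_X\neq0$. Then $\gamma^*\Omega^1_X$ contains a line bundle of positive degree, contradicting the global generation of $\gamma^*T_X$.

\begin{step}
(5) holds.
\end{step}

Assume $p=2$. We have $H^0(X,\MO_X(H))=\Ker(D|_{R_1})=kx_0$. It remains to show that $\pi^*:\Pic X\to\Pic Y$ is injective.

Let $L$ be a line bundle on $X$ such that $\pi^*L$ has a nowhere vanishing section $e$. The operator $\nabla:=1\otimes D$ on $\bigoplus_m L\otimes\pi_*\MO_Y(m)$ satisfies $\nabla^2=0$, and its kernel in degree zero is $L$. Write $\nabla e=\theta e$ with $\theta=\sum a_ix_i\in R_1$. Then $\nabla^2e=0$ gives the following equality in $R_2$:
\[
0=\theta^2+D\theta=a_N^2x_N^2+\sum_{i<N}(a_i^2+a_{i+1})x_i^2.
\]
Hence $\theta=0$. Thus $e$ is a nowhere vanishing section of $L$, as required.
\end{proof}

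\section{Prime Fano threefolds that are not Cohen--Macaulay}

\subsection{A Petri type inequality}

The next lemma refines the weak Brill--Noether inequality \cite[Proposition 3.1]{Tan26}, and its proof uses the same elementary transform.

\begin{lem}\label{l Petri}
Let $X$ be a factorial prime Fano threefold with $H^1(X,\MO_X)=0$, and let $S\in|-K_X|$ be a smooth surface. Set $H:=-K_X|_S$ and take a line bundle $M$ on $S$. Then the kernel of the multiplication map
\[
\mu:H^0(S,M)\otimes H^0(S,H-M)\to H^0(S,H)
\]
has dimension at most $h^1(S,\MO_S)$.
\end{lem}

\begin{proof}
We may assume that $V:=H^0(S,M)$ is nonzero. Let $F$ be the kernel of the evaluation map $\ev:V\otimes\MO_X\to M$. The only associated point of the image of $\ev$ is the generic point of $S$. Hence $F$ is reflexive and $c_1(F)=K_X$. Moreover, $H^0(X,F)=0$.

Let us show that $\End(F)=k$. Otherwise, after subtracting an eigenvalue, we find a nonzero endomorphism with nonzero kernel. Its kernel and image are subsheaves of $F\subset V\otimes\MO_X$. Their first Chern classes are thus nonnegative multiples of $K_X$, and they add up to $K_X$. Taking the reflexive hull of one of them, we get a nonzero reflexive subsheaf $F'\subset F$ with $c_1(F')=0$. The Pl\"ucker coordinates of $F'\subset V\otimes\MO_X$ are constant, so the saturation of $F'$ is $V'\otimes\MO_X$ for a subspace $V'\subset V$. Comparing first Chern classes, we obtain $F'=V'\otimes\MO_X$. This contradicts $H^0(X,F)=0$.

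For a coherent sheaf $G$ on $X$, there is a functorial isomorphism $\mathcal Ext^1_X(M,G)\simeq G\otimes\MO_S(H-M)$. It gives an identification $\Ext^1_X(M,V\otimes\MO_X)=V\otimes H^0(S,H-M)$ and an exact sequence
\[
0\to H^1(S,\MO_S)\to\Ext^1_X(M,M)\to H^0(S,H).
\]
The map $\mu$ is the composite of the last arrow with
\[
\ev_*:\Ext^1_X(M,V\otimes\MO_X)\to\Ext^1_X(M,M).
\]
Hence it suffices to prove that $\ev_*$ is injective.

Take $\tau\in\Ker(\ev_*)$, represented by an extension
\[
0\to V\otimes\MO_X\xrightarrow{\iota}G\xrightarrow{q}M\to0.
\]
Since $\ev_*\tau=0$, there is $\rho:G\to M$ with $\rho\iota=\ev$. Since $H^1(X,\MO_X)=0$, there is $\lambda:V\otimes\MO_X\to G$ with $q\lambda=\ev$. We have $\rho\lambda=\ev\circ\alpha$ for some $\alpha\in\End(V)$. Replacing $\lambda$ by $\lambda-\iota\alpha$, we may assume $\rho\lambda=0$. Then $\lambda(F)\subset\iota(F)$, so $\lambda-c\iota$ kills $F$ for some $c\in k$. It follows that $\lambda-c\iota$ induces a splitting of $q$ on the open set where $\ev$ is surjective. Thus $\tau$, viewed as a section of $V\otimes\MO_S(H-M)$, vanishes at the generic point of $S$. Therefore $\tau=0$.
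\end{proof}

\subsection{Determination of the genus}

\begin{thm}\label{t genus}
Let $X$ be a factorial prime Fano threefold of genus $g$ such that $|-K_X|$ is almost very ample. Assume that $X$ is not Cohen--Macaulay. Then $p=2$, $g=6$, $h^0(X,-K_X)=7$, and a general member of $|-K_X|$ is a non-classical Enriques surface.
\end{thm}

\begin{proof}
Set $H:=-K_X$ and let $\varphi:X\to\P^N$ be the morphism given by $|H|$. Choose a finite set $\Xi\subset\P^N$ such that $X^\circ:=X\setminus\varphi^{-1}(\Xi)$ is smooth and is embedded by $\varphi$. A general member $S\in|H|$ is a smooth connected surface contained in $X^\circ$, and $K_S\sim0$.

\setcounter{step}{0}

\begin{step}\label{s Enriques}
$p=2$, $S$ is a non-classical Enriques surface, and $H^1(X,\MO_X)=0$.
\end{step}

As $\Pic X^\circ\simeq\Z$ and the units on $X^\circ$ are constant, the Kummer sequence gives $H^1(X^\circ,\Q_\ell)=0$. Since $X\setminus X^\circ$ is finite, this group equals the intersection cohomology group $IH^1(X,\Q_\ell)$. The threefold $X\setminus S$ is affine, so $IH^2_c(X\setminus S,\Q_\ell)=0$ by Artin vanishing for perverse sheaves \cite[Section 4.1]{BBD82}. Hence $IH^1(X,\Q_\ell)\to H^1(S,\Q_\ell)$ is surjective. Thus $b_1(S)=0$, and Subsection \ref{ss Enriques} applies to $S$.

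Consider the exact sequences
\[
0\to\MO_X((m-1)H)\to\MO_X(mH)\to\MO_S(mH)\to0.
\]
By (E1), $H^1(S,mH)=0$ for $m\neq0$. By normality, $H^1(X,mH)=0$ for $m\ll0$, and hence for all $m<0$. In particular, the restriction map $H^1(X,\MO_X)\to H^1(S,\MO_S)$ is injective.

Suppose that it is also surjective. Then $H^2(X,(m-1)H)\to H^2(X,mH)$ is injective for every $m$, so all these groups vanish by Serre vanishing. By \cite[Chapter III, Theorem 7.6]{Har77}, $X$ is Cohen--Macaulay, contrary to our assumption. Therefore $h^1(X,\MO_X)<h^1(S,\MO_S)$, and Step \ref{s Enriques} follows from (E1) and (E2).

\medskip

Let $\kappa$ be the function field of the projective space $|H|$ and let $T\subset X^\circ\times_k\kappa$ be the generic member. Then $T_{\ol\kappa}$ is also a non-classical Enriques surface. Set $\Lambda:=\Pic T_{\ol\kappa}\simeq E_{10}$, and let $\Gamma$ be the image of $\operatorname{Aut}(\ol\kappa/\kappa)$ in the isometry group of $\Lambda$. The group $\Gamma$ fixes $H$, and it is finite because $H^\perp\subset\Lambda$ is negative definite.

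\begin{step}\label{s irreducible}
The representation of $\Gamma$ on $H^\perp\otimes\Q$ is irreducible.
\end{step}

We describe the cycles on $T$ and on $T\times_\kappa T$ by means of projective bundles, following Voisin \cite{Voi13}. The incidence variety in $X^\circ\times|H|$ is a projective bundle over $X^\circ$, and $T$ is its generic fibre over $|H|$. The hyperplane class of $|H|$ restricts to zero on $T$, so $\Pic X^\circ\to\Pic T$ is surjective. Taking norms from finite extensions of $\kappa$, we get $(\Lambda\otimes\Q)^\Gamma=\Q H$.

Similarly, as $\varphi$ is injective on $X^\circ$, the variety of triples $(x,y,S')$ with $S'\in|H|$ and distinct points $x,y\in S'\cap X^\circ$ is a projective bundle over the complement of the diagonal in $X^\circ\times X^\circ$. Its generic fibre over $|H|$ is the complement of the diagonal $\Delta_T$ in $T\times_\kappa T$. By the localisation sequence, $\CH^2(T\times_\kappa T)$ is generated by $\Delta_T$ and the image of $\CH^2(X^\circ\times X^\circ)$.

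The image of $H^2(X^\circ,\Q_\ell(1))$ in $H^2(T_{\ol\kappa},\Q_\ell(1))=\Lambda\otimes\Q_\ell$ consists of invariant classes, so it lies in $\Q_\ell H$. By the K\"unneth formula for $X^\circ\times X^\circ$, the $(2,2)$-component of the class of any cycle in $\CH^2(T\times_\kappa T)$ is a linear combination of $H\otimes H$ and the $(2,2)$-component of $\Delta_T$.

Now take $\xi\in(\Lambda\otimes\Lambda)^\Gamma$. It is the class of a sum of products of divisors defined over a finite extension $\kappa'/\kappa$. The pushforward of this cycle to $T\times_\kappa T$ has class $[\kappa':\kappa]\,\xi$. Hence $(\Lambda\otimes\Lambda)^\Gamma$ has rank at most two. Since $\Lambda$ is self-dual and $\Lambda\otimes\Q=\Q H\oplus(H^\perp\otimes\Q)$, we obtain $\End_\Gamma(H^\perp\otimes\Q)=\Q$. As $\Gamma$ is finite, this proves Step \ref{s irreducible}.

\begin{step}\label{s lattice}
$H=m\omega$ in $\Lambda$ for some integer $m\geq1$ and some $\omega\in\Lambda$ with $\omega^2\in\{4,10\}$.
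\end{step}

Write $H=m\omega$ with $\omega$ primitive. By (E3), we may assume that the stabiliser of $H$ is generated by the reflections in those $\alpha_i$ which are orthogonal to $H$. This stabiliser contains $\Gamma$, so it acts irreducibly on the nine-dimensional space $H^\perp\otimes\Q$. Thus exactly nine of the $\alpha_i$ are orthogonal to $H$, and their diagram is connected. The omitted vector is therefore $\alpha_0$, $\alpha_1$, or $\alpha_9$, and the remaining diagram is $A_9$, $D_9$, or $\widetilde E_8$, respectively. The last case is excluded because $H^\perp$ is definite.

The nine vectors are part of a basis of $\Lambda$, and hence form a basis of $H^\perp$. As $\Lambda$ is unimodular, $\omega^2$ equals the absolute value of the discriminant of $H^\perp$. This is $10$ for $A_9$ and $4$ for $D_9$.

\begin{step}
$m=1$ and $\omega^2=10$.
\end{step}

By spreading out $\omega$, we find a line bundle $M$ on the general member $S$ with $H|_S\sim mM$ and $M^2=\omega^2\geq4$. The Riemann--Roch theorem gives $h^0(S,M)=1+\frac12M^2\geq3$.

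Suppose $m\geq2$, and choose a nonzero section $s\in H^0(S,(m-2)M)$. The assignment $a\wedge a'\mapsto a\otimes a's-a'\otimes as$ embeds $\wedge^2H^0(S,M)$ into the kernel of
\[
H^0(S,M)\otimes H^0(S,H-M)\to H^0(S,H).
\]
So this kernel has dimension at least three. By Step \ref{s Enriques} and Lemma \ref{l Petri}, its dimension is at most one, a contradiction. Hence $m=1$.

If $\omega^2=4$, then $h^0(S,H)=3$, which is impossible since $\varphi$ embeds $S$. Therefore $H^3=10$, that is, $g=6$. Finally, $H^1(X,\MO_X)=0$ implies $h^0(X,H)=1+h^0(S,H)=7$.
\end{proof}

\subsection{Existence}

\begin{thm}\label{t example}
Assume $p=2$. Let $Y\subset\P^3\times\P^3$ be the zero scheme of three general symmetric bilinear forms $B_1,B_2,B_3$, and let $\sigma$ be the involution of $Y$ exchanging the factors. Then $X:=Y/\langle\sigma\rangle$ is a terminal factorial prime Fano threefold of genus six such that $|-K_X|$ is almost very ample. Moreover, $X$ is not Cohen--Macaulay.
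\end{thm}

\begin{proof}
Let $q:Y\to X$ be the quotient morphism.

\setcounter{step}{0}

\begin{step}\label{s fixed}
$Y$ is a smooth threefold and $\sigma$ has exactly one fixed point $P$. The maximal ideal $\m\subset\MO_{Y,P}$ has generators $x_1,x_2,x_3$ such that
\begin{equation}\label{e sigma}
\sigma x_j-x_j\equiv\lambda_j^2\pmod{\m^3},
\end{equation}
where $\lambda_1,\lambda_2,\lambda_3$ are independent linear forms in $x_1,x_2,x_3$.
\end{step}

The symmetric bilinear forms define the morphism
\[
\psi:\P^3\times\P^3\to\P^9,\qquad (x,y)\mapsto x\cdot y\in\operatorname{Sym}^2k^4.
\]
By unique factorisation, its nonempty fibres are the $\sigma$-orbits. If $x$ and $y$ are independent and $a\cdot y+x\cdot a'\in k\,x\cdot y$, then $a\in kx$ and $a'\in ky$. Thus $\psi$ is unramified off the diagonal. By the Bertini theorem for unramified morphisms, $Y$ is smooth of dimension three there.

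Since $p=2$, we can write $B_j(x,x)=\lambda_j(x)^2$ for linear forms $\lambda_j$. For general $B_j$, the forms $\lambda_j$ are independent, so they have a unique common zero $e\in\P^3$, and the three linear forms $B_j(e,-)$ are independent as well. Indeed, these conditions are open and hold for $B_j=x_0y_j+x_jy_0+x_jy_j$. Hence $P:=(e,e)$ is the only fixed point.

Choose coordinates such that $e=[1:0:0:0]$ and $B_j(e,x)=x_j$. On the chart $x_0=y_0=1$, the equations of $Y$ are
\[
x_j+y_j+b_j(x,y)=0\qquad(j=1,2,3),
\]
where $b_j$ is bilinear and $b_j(x,x)=\lambda_j(x)^2$. Therefore $Y$ is smooth at $P$ and (\ref{e sigma}) holds.

\begin{step}
$X$ is a factorial prime Fano threefold of genus six, $|-K_X|$ is almost very ample, and $X$ is not Cohen--Macaulay.
\end{step}

The Segre variety $\P^3\times\P^3$ is arithmetically Cohen--Macaulay, and its successive sections by $B_1,B_2,B_3$ are local complete intersections. Hence $Y$ is connected, and the Grothendieck--Lefschetz theorem \cite[Expos\'e XII, Section 3]{SGA2} gives $\Pic Y=\Pic(\P^3\times\P^3)$. In particular, $(\Pic Y)^\sigma$ is generated by $\MO_Y(1,1)\simeq\omega_Y^{-1}$.

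The variety $X$ is normal and $q$ is \'etale off $P$. The kernel of $q^*:\Cl X\to(\Pic Y)^\sigma$ is therefore $H^1(\Z/2,k^\times)$, which vanishes because $p=2$. The morphism $\psi$ induces a finite morphism $\varphi:X\to\P^6$, and $H:=\varphi^*\MO(1)$ pulls back to $\MO_Y(1,1)$. Thus $\Cl X=\Z H$, $-K_X\sim H$, and $H^3=\frac12\binom63=10$.

The morphism $\varphi$ is injective, and it is unramified off $q(P)$. Hence it is a closed immersion over the complement of one point. As $\varphi$ is given by a subsystem of $|-K_X|$, the latter is almost very ample.

A general member $S\in|H|$ has an \'etale double cover $q^{-1}(S)$ with $\chi(\MO_{q^{-1}(S)})=2$, so $\chi(\MO_S)=1$. If $X$ were Cohen--Macaulay, then Serre duality would give $\chi(\MO_S)=\chi(\MO_X)-\chi(\omega_X)=2\chi(\MO_X)$, which is even. Thus $X$ is not Cohen--Macaulay.

\begin{step}
$X$ is terminal.
\end{step}

Let $E$ be a prime divisor over $X$ with centre $q(P)$. Let $F$ be a prime divisor over $Y$ lying above $E$, with normalised valuation $v$. Denote their valuation rings by $R_E\subset R_F$, the ramification index by $\epsilon\in\{1,2\}$, and the valuation of the different by $d$. Since $K_Y=q^*K_X$,
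\[
\epsilon\cdot a(E,X)=a(F,Y)-d.
\]
So it is enough to show $d<a(F,Y)$. Set $\mu:=\min_j v(x_j)\geq1$. As $Y$ is smooth, $a(F,Y)\geq3\mu-1$.

If $\sigma$ does not fix $v$, then $d=0$ and we are done. Otherwise $R_F=R_E\oplus R_Et$ for some $t$, and $d=v(\sigma t-t)$. Consequently,
\begin{equation}\label{e different}
d\leq v(\sigma a-a)\qquad\text{for every }a\in R_F.
\end{equation}
Choose $j$ with $v(\lambda_j)=\mu$. Then $v(\sigma x_j-x_j)=2\mu$ by (\ref{e sigma}). Pick a rational function $c$ on $X$ with $v(c)=-\epsilon\lfloor\mu/\epsilon\rfloor$. Applying (\ref{e different}) to $a=cx_j$, we get
\[
d\leq2\mu-\epsilon\lfloor\mu/\epsilon\rfloor\leq\mu+1.
\]
Hence $d<a(F,Y)$, except possibly when $\mu=1$ and $a(F,Y)=2$.

In this remaining case, $F$ is the exceptional divisor of the blowup of $Y$ at $P$. The cubic form $x_2\lambda_1^2-x_1\lambda_2^2$ is nonzero, because $x_1/x_2$ is not a square. By (\ref{e sigma}), the element $a:=x_1/x_2\in R_F$ satisfies $v(\sigma a-a)=3-2=1$. Therefore $d\leq1<2=a(F,Y)$, as required.
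\end{proof}

\end{document}
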